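\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sad}{\mathrm{sc}}
\newcommand{\cyl}{\mathrm{mod}}
\newcommand{\area}{\mathrm{area}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\vol}{vol}

\title[The dimension of bounded geodesics]{The Hausdorff dimension of bounded geodesics in moduli spaces of quadratic differentials}
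\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We compute the Hausdorff dimension of the set of Teichm\"uller geodesics that stay in a prescribed large compact set. For every compact invariant set whose entropy is within $1$ of the maximum, the codimension equals the loss of entropy, and the bound $1$ is sharp. For the $\eps$-thick part we find the first order term in $\eps$ on every Teichm\"uller disc, in every orbit closure, in Thurston's sphere and for interval exchanges. The coefficient is a Siegel--Veech constant.
\end{abstract}

\maketitle

\section{Introduction}
In 1928 Jarn\'ik \cite{Ja} proved that the badly approximable numbers have Hausdorff dimension one. He did so by estimating the dimension of the numbers that are badly approximable with a given constant. Work of Hensley \cite{He} gives the sharp form of his estimates:
\begin{equation}\label{eq:hensley}
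\dim\{\alpha:\liminf_{n\to\infty} n\|n\alpha\|\ge\eps\}=1-\frac{6}{\pi^2}\eps+o(\eps).
\end{equation}
Simmons \cite{Si} found the analogue for systems of linear forms. The numbers in (\ref{eq:hensley}) are the endpoints of the rays on the modular surface that converge to a certain compact invariant set of the geodesic flow. Since the dynamics on the boundary is conformal, there is also an exact formula: their dimension is proportional to the entropy of that set.

We prove both statements for the Teichm\"uller flow $g_t$ in genus $g>1$. Bounded Teichm\"uller rays are known to be plentiful. Kleinbock and Weiss \cite{KW} showed that they have full dimension in every Teichm\"uller disc. Chaika, Cheung and Masur \cite{CCM} showed that they form a winning set, as do the corresponding Diophantine foliations of McMullen \cite{Mc}. These theorems concern the union over all compact sets. For a fixed compact set less was known. Marchese, Trevi\~no and Weil \cite{MTW} gave upper and lower bounds for the codimension on a disc, of different orders in $\eps$. Marchese \cite{Mar} found the first order term for lattice surfaces, where the problem is one about Fuchsian groups. Hamenst\"adt \cite{Ha} showed that the entropy of compact invariant sets approaches the maximum.

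Let $\Q_g$ be the moduli space of unit area holomorphic quadratic differentials. Let $\ell(q)$ be the length of the shortest closed hyperbolic geodesic on the Riemann surface of $q$. Let $D_\eps\subset\PMF$ be the set of vertical foliations of those $q$ for which $\liminf_{t\to\infty}\ell(g_tq)\ge\eps$. The union of the $D_\eps$ is the set of Diophantine foliations. Let $h_\eps$ be the topological entropy of the flow on the compact set
$$X_\eps=\{q\in\Q_g:\ell(g_tq)\ge\eps\text{ for all }t\in\R\}.$$

\begin{thm}\label{thm:pmf}
If $h_\eps>6g-7$, which is the case for all small $\eps$, then
$$\dim D_\eps=3g-4+\frac{h_\eps}{2}.$$
As $\eps\to0$,
$$\dim D_\eps=6g-7-\frac{3}{\pi^3}\left(\lambda_1^++\dots+\lambda_g^+-\frac{5(g-1)}{18}\right)\eps+o(\eps),$$
where the $\lambda_i^+$ are the nonnegative Lyapunov exponents of the Hodge bundle over the principal stratum of $\Q_g$.
\end{thm}

Dimension in $\PMF$ is measured in train track coordinates. In genus two the sum of the exponents is $4/3$, so $\dim D_\eps=5-\frac{19}{6\pi^3}\eps+o(\eps)$.

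The exact formula does not depend on the shape of the compact set. Let $\M$ be an $\SL(2,\R)$ orbit closure in a stratum, for instance a component of the stratum. By \cite{EMi,EMM} it is linear in period coordinates, has real dimension $2d-1$ for some integer $d$, and carries an ergodic invariant probability measure $\mu$ of Lebesgue class. The entropy of $\mu$ is $d$. For a compact $g_t$-invariant set $X$ put $\Delta(X)=d-h_{\rm top}(X)$. Let $W(X)$ be the set of $q\in\M$ whose ray eventually stays in every neighborhood of $X$.

\begin{thm}\label{thm:stratum}
Let $X\subset\M$ be any compact $g_t$-invariant set with $\Delta=\Delta(X)<1$. Then
\begin{enumerate}
\item $\dim X=\dim\M-\Delta$;
\item $\dim W(X)=\dim\M-\Delta/2$;
\item for $\mu$-almost every $q$, the set of directions $\theta$ with $r_\theta q\in W(X)$ has dimension $1-\Delta/2$.
\end{enumerate}
When $\M$ is the principal stratum, the same holds for compact invariant subsets of $\Q_g$.
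\end{thm}

The flow expands its unstable leaves at many different rates. For such systems entropy does not in general determine dimension \cite{LY}, and known formulas usually require a typical parameter or low dimension, as in \cite{BHR}. Theorem~\ref{thm:stratum} holds for every $X$ because of the following fact about measures. Write $\Delta(m)=d-h(m)$.

\begin{thm}\label{thm:measure}
Let $m$ be an ergodic $g_t$-invariant probability measure on $\M$ with $\Delta(m)<1$. Then every $\SL(2,\R)$-invariant Borel set that is null for $\mu$ is null for $m$. For $\mu$-almost every $q$, the directions whose rays equidistribute with respect to $m$ have dimension at least $1-\Delta(m)/2$.
\end{thm}

In other words, $m$ is absolutely continuous transversally to the Teichm\"uller discs. The constant $1$ is sharp in both theorems. Take for $\M$ the golden eigenform locus in genus two, where $d=3$. It contains the closed orbit of the regular decagon \cite{Mc2}, whose Haar measure has $\Delta=1$. Compact invariant subsets of this orbit have $\Delta$ arbitrarily close to $1$, and they have codimension at least $2$.

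The first order term can be found on every disc, with no exceptions. Let $\pi c_\sad(\M)$ be the $\mu$-average of the number of unoriented directions that contain a saddle connection of length at most $1$. Let $\pi c_\cyl(\M)$ be the average number that contain a cylinder of modulus at least $1$. These are Siegel--Veech constants \cite{Ve}, positive and finite. For a saddle connection $\gamma$, let $\theta_\gamma\in\R/\pi\Z$ be the angle that makes it vertical.

\begin{thm}\label{thm:disc}
Let $q\in\Q_g$ be arbitrary, and let $\M$ be its orbit closure in its stratum. As $\eps\to0$,
\begin{align*}
\dim\{\theta:\liminf_{|\gamma|\to\infty}|\gamma|^2|\theta-\theta_\gamma|\ge\eps\}&=1-2c_\sad(\M)\,\eps+o(\eps),\\
\dim\{\theta:\liminf_{t\to\infty}\ell(g_tr_\theta q)\ge\eps\}&=1-\tfrac1\pi c_\cyl(\M)\,\eps+o(\eps).
\end{align*}
The error terms are uniform over all $q$ with orbit closure $\M$.
\end{thm}

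The proof also gives the limit distribution that corresponds to Masur's logarithm law \cite{M3}. For continued fractions this is due to Galambos \cite{Ga}.

\begin{thm}\label{thm:law}
Let $q$ and $\M$ be as in Theorem~\ref{thm:disc}, and let $\theta$ be uniformly distributed. For every $x>0$,
$$\lim_{T\to\infty}\operatorname{Prob}\Big(\min_{0\le t\le T}\ell(g_tr_\theta q)\ge \frac xT\Big)=e^{-2c_\cyl(\M)x/\pi}.$$
\end{thm}

For an interval exchange $f$ of $[0,1)$, let $e_k(f)$ be the length of the shortest interval of continuity of $f^k$.

\begin{cor}\label{cor:iet}
Fix an irreducible permutation on $n$ letters whose suspensions have no marked regular points. Let $\M$ be the component of a stratum that contains them. Then
$$\dim\{f:\liminf_{k\to\infty}k\,e_k(f)\ge\eps\}=n-1-2c_\sad(\M)\,\eps+o(\eps).$$
\end{cor}

Theorems~\ref{thm:disc} and~\ref{thm:law} are proved in Section~\ref{S:disc}. Theorems~\ref{thm:measure} and~\ref{thm:stratum} are proved in Section~\ref{S:entropy} by an independent argument, and Theorem~\ref{thm:pmf} combines the two. We do not prove that the exact formula of Theorem~\ref{thm:stratum}(3) holds for every $q$ with dense orbit, and we do not determine $\dim D_\eps$ when $h_\eps\le6g-7$.

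\section{Hausdorff dimension}\label{S:dim}

\subsection{Slices}
We use Marstrand's inequality \cite{Mars}: if the sections of $A\subset\R^a\times\R^b$ over the points of $B\subset\R^a$ all have dimension at least $\delta>0$, then $\dim A\ge\dim B+\delta$. Recall also that $\dim(B\times\R^b)=\dim B+b$.

\begin{lemma}\label{lem:fubini}
Let a Lie group $H$ act smoothly on a manifold, and let $W$ be a subset of the manifold. Suppose that $\{k\in H:kq\in W\}$ has codimension at most $\alpha<\dim H$ for all $q$ in a set that is not Lebesgue null. Then $\codim W\le\alpha$.
\end{lemma}
\begin{proof}
The set $\{(k,q):kq\in W\}$ has codimension at most $\alpha$. The diffeomorphism $(k,q)\mapsto(k,kq)$ takes it to $H\times W$.
\end{proof}

\subsection{Sketch of the proofs}
On the torus, (\ref{eq:hensley}) is explained as follows. One removes from $[0,1]$ an interval of radius $\eps/n^2$ about each reduced fraction with denominator $n$. For $n\le e^T$ these intervals have total length about $12\eps T/\pi^2$. This proportion is lost each time the scale shrinks by $e^{-2T}$, which gives codimension $6\eps/\pi^2$.

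In higher genus the directions of saddle connections are not separated, so the removed intervals can overlap heavily. The surface also changes from one scale to the next, and may come close to smaller orbit closures with other constants. We show that an overlap forces one of three rare events. We control the smaller orbit closures with the Margulis functions of \cite{EMM}, which were used for dimension bounds in \cite{AAEKMU}.

For Theorem~\ref{thm:measure}, suppose that $m$ lives on a null union of discs. We estimate the volume of the points that follow $m$-typical orbits for time $T$. Entropy gives the lower bound $e^{-\Delta T}$, up to subexponential factors. These points also spend most of their time in a set that has small measure and is thick along the discs. A geodesic in a disc is shadowed by a random walk, and by a theorem of Avila and Gou\"ezel this walk leaves small sets as fast as it would in the hyperbolic plane. This gives the upper bound $e^{-T}$, so $\Delta\ge1$.

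\section{Quadratic differentials, orbit closures, and short vectors}\label{S:qd}

\subsection{Notation}
Let $G=\SL(2,\R)$ and
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
r_\theta=\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.$$
We often use $g_tu_s=u_{se^{2t}}g_t$. Lengths of vectors are Euclidean, and $\sys(q)$ is the length of the shortest saddle connection of $q$.

If $p$ is lower triangular, then $g_tp=\pm k_tg_{t+a}$ with $a$ fixed and $k_t\to I$. So the rays of $q$ and $pq$ are asymptotic. For $k\in G$ we can write $u_sk=p\,r_{\theta(s)}$ with $p$ lower triangular. Here $\theta(s)$ is the direction of the first row of $u_sk$, and $s\mapsto\theta(s)$ is a diffeomorphism from $\R$ onto $\R/\pi\Z$ minus a point. When computing dimensions of sets of rays, we may therefore replace the circle through $q$ by any horocycle in $Gq$.

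\subsection{Orbit closures}
Fix an orbit closure $\M$. An \emph{exceptional set} is a finite, possibly empty, union $\N$ of orbit closures properly contained in $\M$. Put
$$\langle\psi\rangle_{q,T}=\frac1T\int_0^T\!\!\int_0^1\psi(g_tu_sq)\,ds\,dt.$$
We quote four results. Those stated for Abelian differentials apply here, as usual, through the orientation double cover.

\smallskip
\noindent(F1) \cite[Theorem 2.11]{EMM}. Given $\psi\in C_c(\M)$ and $\eta>0$, there is an exceptional set $\N$ with the following property. For each compact $F\subset\M\setminus\N$, all large $T$ and all $q\in F$, we have $|\langle\psi\rangle_{q,T}-\int\psi\,d\mu|<\eta$.

\smallskip
\noindent(F2) \cite[Proposition 2.13]{EMM}. For each exceptional set $\N$ there are a constant $B$ and a function $f_\N:\M\setminus\N\to[1,\infty)$, bounded on compact sets and with relatively compact sublevel sets, with the following property. For each $\kappa>0$, every sufficiently large integer $b=e^{2T}$ and all $q\notin\N$,
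$$\frac1b\sum_{j=0}^{b-1}f_\N(g_Tu_{j/b}q)\le\kappa f_\N(q)+B.$$
In \cite{EMM} the left side is a circle average. Our sum is at most a constant times that average, because $f_\N$ changes by a bounded factor under bounded elements of $G$.

\smallskip
\noindent(F3) \cite[\S5]{EMa}. The number of saddle connections of length at most $L$ is at most $C_L\sys(q)^{-9/8}$. There is a constant $C$, depending only on the stratum, such that for each compact $F$, all large $T$ and all $q\in F$, we have $\langle\sys^{-5/4}\rangle_{q,T}\le C$. For the independence of $C$ from $F$ see \cite{At,Do}.

\smallskip
\noindent(F4) \cite{AG}. For each $\kappa>0$, the spectrum in $[0,\frac14-\kappa]$ of the leafwise Laplacian on $L^2(\SO(2)\backslash\M,\mu)$ consists of finitely many eigenvalues of finite multiplicity.

\smallskip
By (F1) and (F3), $\sys^{-5/4}$ is $\mu$-integrable. Moreover, for $q\in F$ and large $T$,
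\begin{equation}\label{eq:tail}
\langle\sys^{-9/8}1_{\{\sys\le\rho\}}\rangle_{q,T}\le C\rho^{1/8}.
\end{equation}
It follows that (F1) holds for any $\psi$ that is continuous at $\mu$-almost every point and satisfies $0\le\psi\le C\sys^{-9/8}$. Indeed, up to the error (\ref{eq:tail}), such a function lies between two functions in $C_c(\M)$ with nearly equal integrals.

\subsection{Sets of vectors}
Let $\Lambda_\sad(q)\subset\R^2$ be the set of holonomy vectors of saddle connections, taken with both signs. Let $\Lambda_\cyl(q)$ be the set of vectors $\pm v/\sqrt A$, where $v$ is the holonomy and $A$ the area of a maximal cylinder. The squared length of such a vector is the reciprocal of the modulus of the cylinder. For $0<a\le1$ put $\Lambda_a=\Lambda_\cyl\cup a^{-1/2}\Lambda_\sad$.

Let $\Lambda$ be any of these. It is $G$-equivariant and its vectors have length at least $\sys(q)$. Each saddle connection bounds at most two cylinders, so the counting bound of (F3) applies to $\Lambda$. Let $\Lambda^*(q)$ consist of the vectors of $\Lambda(q)$ that are shortest in their direction, and put
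$$\lambda(q)=\tfrac12\min\{|v|^2:v\in\Lambda(q)\}.$$
A $G$-invariant Radon measure on $\R^2\setminus\{0\}$ is a multiple of area. Hence there is a constant $c$ with
\begin{equation}\label{eq:SV}
\int\#(\Lambda^*(q)\cap R)\,d\mu(q)=2c\operatorname{Area}(R)
\end{equation}
for all Borel sets $R$. The subscripts $\sad$, $\cyl$ and $a$ on $\lambda$ and $c$ indicate the choice of $\Lambda$. The constants $c_\sad$ and $c_\cyl$ are those of the introduction, and
\begin{equation}\label{eq:ca}
c_\cyl\le c_a\le c_\cyl+a\,c_\sad.
\end{equation}

Call a smooth point $q\in\M$ \emph{generic} if any two parallel saddle connections of $q$ stay parallel at nearby points of $\M$. Each parallelism is an algebraic equation in period coordinates, so almost every point is generic.

\begin{lemma}\label{lem:generic}
Let $q$ be generic and $L>0$. If $q'\in\M$ is close enough to $q$, then every saddle connection or cylinder of $q'$ of length at most $L$ is the continuation of one on $q$.
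\end{lemma}
\begin{proof}
Its homotopy class has length at most $2L$ on $q$, so there are finitely many classes to consider. Represent one by a geodesic chain of saddle connections on $q$. At a junction, an angle greater than $\pi$ stays greater than $\pi$. An angle equal to $\pi$ lies between parallel segments, so it stays equal to $\pi$. The same chain is therefore geodesic on $q'$, with the same straight angles. If it is a single saddle connection on $q'$, or bounds a cylinder there, then the same is true on $q$.
\end{proof}

\subsection{Hyperbolic length}
We need Minsky's estimate for short curves \cite{Mi} with a sharp multiplicative constant.

\begin{lemma}\label{lem:hyp}
Fix $a,\eta>0$. For all small $\eps$,
$$\{\lambda_a\ge(1+\eta)\eps/2\pi\}\subset\{\ell\ge\eps\}\subset\{\lambda_\cyl\ge\eps/2\pi\}.$$
\end{lemma}
\begin{proof}
Let $\alpha$ be a simple closed curve of hyperbolic length $\ell_\alpha$, and let $Z$ be its flat cylinder, possibly empty. The annular cover has modulus $\pi/\ell_\alpha$, so $\Mod Z\le\pi/\ell_\alpha$. This gives the second inclusion. The collar lemma gives $1/\Ext(\alpha)\ge\pi/\ell_\alpha-1$. The first inclusion will therefore follow from
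\begin{equation}\label{eq:ext}
1/\Ext(\alpha)\le\Mod Z+C(1+|\log\sys(q)|).
\end{equation}

Let $D(z)$ be the larger of $\sys(q)$ and the distance from $z$ to the zeroes. The $r$-neighborhood of the zeroes has area at most $\min(Cr^2,1)$, so $\int D^{-2}\le C(1+|\log\sys(q)|)$. Let $w$ be the circumference of $Z$, and multiply the flat metric by $\max(1_Z/w,\,4/D)$. The new area is bounded by the right side of (\ref{eq:ext}). It suffices to show that every curve $\beta$ homotopic to $\alpha$ has new length at least $1$.

Suppose not, and let $z\in\beta$ maximize $D$. The flat length $l$ of $\beta$ satisfies $\sys(q)\le l<D(z)/4$, so $D(z)$ is the distance to the zeroes. In the universal cover, the ball of radius $D(z)$ about a lift of $z$ is Euclidean. On the concentric ball of radius $3l$, the deck transformation of $\beta$ has the form $\zeta\mapsto\pm\zeta+v$ with $|v|\le l$. It has no fixed point, so it is a translation. Every point of $\beta$ then lies on a nonsingular closed geodesic homotopic to $\alpha$. Thus $\beta\subset Z$, and its new length is at least $1$, a contradiction.
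\end{proof}

\subsection{Nearby surfaces}
For a tangent vector $v$ in period coordinates, let $\|v\|_q=\sup_\gamma|v(\gamma)|/|\gamma|$, the supremum being over the saddle connections of $q$. This norm is continuous and defines a complete metric on the stratum \cite{AGY}, in which $g_t$ is $e^{2|t|}$-Lipschitz.

\begin{lemma}\label{lem:near}
Let $q$ range over a compact subset of $\M$, let $q'$ be within $e^{-2T}/T$ of $q$, and let $|t|\le T$. As $T\to\infty$, the ratios $\sys(g_tq')/\sys(g_tq)$ and $\ell(g_tq')/\ell(g_tq)$ tend uniformly to $1$. If $K$ is compact in $\M$ or in $\Q_g$, and $E$ is a neighborhood of $K$ there, then for large $T$ the condition $g_tq\in K$ implies $g_tq'\in E$.
\end{lemma}
\begin{proof}
A triangulation gives a piecewise affine map from $q$ to $q'$ that preserves the zeroes and has derivative $I+O(e^{-2T}/T)$. The induced map from $g_tq$ to $g_tq'$ has derivative $I+O(1/T)$. It is nearly isometric and nearly conformal, which gives the first assertion.

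The second assertion in $\M$ follows from the Lipschitz bound. In $\Q_g$, suppose that $g_tq$ converges, with suitable markings, along a sequence with $T\to\infty$. The maps above show that the Riemann surface and the vertical foliation of $g_tq'$ have the same limits as those of $g_tq$. These data determine a quadratic differential, so $g_tq'$ has the same limit.
\end{proof}

We use this lemma together with the following volume count. If the $e^{-2T}/T$-neighborhood of a relatively compact set $A\subset\M$ has measure $O(e^{-\alpha T})$, then
\begin{equation}\label{eq:cover}
\codim A\ge\alpha/2.
\end{equation}

\section{Proofs of Theorem~\ref{thm:disc} and Theorem~\ref{thm:law}}\label{S:disc}

Fix one of the sets $\Lambda$, with its function $\lambda$ and constant $c$. Define the set of survivors
$$S(q,\eps,T)=\{s\in[0,1]:\lambda(g_tu_sq)\ge\eps\text{ for }0\le t\le T\}.$$
Constants depend only on $\M$ and $\Lambda$ unless a subscript shows otherwise.

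\subsection{One block of time}

\begin{prop}\label{prop:block}
Given $\eta>0$, there are $\tau_0>0$ and an exceptional set $\N$ with the following property. For each compact $F\subset\M\setminus\N$ and all small $\eps$, if $q\in F$ and $\eps^{-1/2}\le T\le\tau_0/\eps$, then
$$(4c-\eta)\eps T\le1-|S(q,\eps,T)|\le(4c+\eta)\eps T.$$
\end{prop}

\begin{proof}
It is enough to prove this for small $\eta$, with $O(\eta)$ in place of $\eta$.

\textit{Step 1.} We choose $\tau_0$ and $\N$. Let
$$R=\{(x,y):1\le y\le e,\ |xy|\le1\},\qquad\Phi(q)=\#(\Lambda^*(q)\cap R).$$
The region $R$ has area $2$, so $\int\Phi\,d\mu=4c$. By Lemma~\ref{lem:generic}, $\Phi$ is locally constant at each generic point with no vector on $\partial R$. By (\ref{eq:SV}) this is almost every point. Since $\Phi\le C\sys^{-9/8}$, (F1) applies to $\Phi$.

Put $\rho=\eta^8$ and $\tau_0=\eta^{10}$. Let $K_\xi$ be the closure of the set of $q$ with $\sys(q)\ge\rho$ for which there are $v,v'\in\Lambda(q)$ of length at most $5$ with $0<|v\wedge v'|\le\xi$. These sets are compact. By Lemma~\ref{lem:generic}, their intersection over $\xi>0$ contains no generic point. So we can fix $\xi>0$ and $\chi\in C_c(\M)$ with $\chi\ge\Phi1_{K_\xi}$ and $\int\chi\,d\mu<\eta$. Let $\N$ be the union of the exceptional sets given by (F1) for $\Phi$ and $\chi$.

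\textit{Step 2.} We find the total length of the removed intervals. Let $q\in F$. For $v=(x,y)\in\Lambda^*(q)$ with $y>0$, put $s_v=-x/y$, so that
\begin{equation}\label{eq:vector}
g_tu_sv=(e^ty(s-s_v),\,e^{-t}y).
\end{equation}
Define
$$J_v=\{s:|s-s_v|<\eps y^{-2}\},\qquad P_v=[\log y-1,\log y]\times[s_v-y^{-2},s_v+y^{-2}].$$
Then $g_tu_sv\in R$ exactly when $(t,s)\in P_v$, and $|J_v|=\eps\operatorname{Area}(P_v)$. Let $\V(T)$ be the set of $v$ with $P_v\subset[0,T]\times[0,1]$. Let $\V_0$ be the set of $v$ for which $P_v$ meets $[0,\infty)\times[0,1]$ without being contained in it.

The vectors of $\V_0$ with $y\le e$ have bounded length. For any other $v\in\V_0$, either $g_kv$ or $g_ku_1v$ lies in $R$, where $k=\lfloor\log y\rfloor$. By (F3) there are $O_F(e^{9k/8})$ such vectors for each $k$, and each rectangle has area $O(e^{-2k})$. So the rectangles of $\V_0$ have total area $O_F(1)$. It follows that
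$$(T-1)\langle\Phi\rangle_{q,T-1}-O_F(1)\le\sum_{v\in\V(T)}\operatorname{Area}(P_v)\le T\langle\Phi\rangle_{q,T}.$$
For large $T$ this gives
\begin{equation}\label{eq:total}
\sum_{v\in\V(T)}|J_v|=(4c+O(\eta))\eps T.
\end{equation}

\textit{Step 3.} We prove the upper bound. Suppose $s\in[0,1]$ is not a survivor. Then $|g_tu_sv|^2<2\eps$ for some $t\in[0,T]$ and some $v=(x,y)\in\Lambda^*(q)$ with $y\ge0$. In particular $|x+sy|<\sqrt{2\eps}$ and $y\le e^T$. Since $F$ is compact and $\eps$ is small, $y$ is bounded below in terms of $F$. By (\ref{eq:vector}), $s\in J_v$. If $y\le e$, there are $O_F(1)$ possibilities for $v$, each with $|J_v|=O_F(\eps)$. Otherwise $v\in\V(T)\cup\V_0$. The upper bound now follows from Step 2.

\textit{Step 4.} We prove the lower bound. Put $T'=T-\frac12\log(1/\eps)$, so that $T'/T\to1$. If $v\in\V(T')$, then no point of $J_v$ is a survivor, as one sees by taking $e^t=y/\sqrt\eps$ in (\ref{eq:vector}). Call $v\in\V(T')$ \emph{redundant} if $J_v$ meets $J_{v'}$ for another $v'=(x',y')\in\V(T')$ with $y'\le y$. The intervals of the vectors that are not redundant are disjoint. By (\ref{eq:total}), it remains to show that the rectangles of the redundant vectors have total area $O(\eta T)$.

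Let $H$ be the union of the intervals $J_v$, $v\in\V(T')$, each enlarged three times about its center. By (\ref{eq:total}), $|H|\le C\tau_0$. Let $v$ be redundant because of $v'$, let $(t,s)\in P_v$, and put $z=g_tu_sq$. We have
$$|s_v-s_{v'}|<2\eps/y'^2,\qquad|s-s_{v'}|<1/y^2+2\eps/y'^2.$$
If $y'>\sqrt\eps\,y$, then $|s-s_{v'}|<3/y^2$, and (\ref{eq:vector}) gives $|g_tu_sv'|\le5y'/y$. There are three cases.
\begin{itemize}
\item If $y'\le\sqrt\eps\,y$, then $s\in H$.
\item If $\sqrt\eps\,y<y'\le\rho y$, then $\sys(z)\le5\rho$.
\item If $y'>\rho y$, then $g_tu_sv$ and $g_tu_sv'$ have length at most $5$. They are not parallel, by the definition of $\Lambda^*$. For small $\eps$ we have $|v\wedge v'|=yy'|s_v-s_{v'}|\le2\eps/\rho\le\xi$. So $z\in K_\xi$ or $\sys(z)<\rho$.
\end{itemize}
The total area in question is therefore at most
$$\int_0^T\!\!\int_{H\cap[0,1]}\Phi(g_tu_sq)\,ds\,dt+T\langle\Phi1_{\{\sys\le5\rho\}}\rangle_{q,T}+T\langle\chi\rangle_{q,T}.$$
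Since $\Phi^{10/9}\le C\sys^{-5/4}$, H\"older's inequality and (F3) bound the first term by $CT|H|^{1/10}=O(\eta T)$. The second term is $O(\eta T)$ by (\ref{eq:tail}). The third is at most $2\eta T$ by the choice of $\N$.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:iterate}
Given $\eta>0$, there is an exceptional set $\N$ such that the following holds for each small $\tau>0$ and all $\eps<\eps_0(\tau)$. Put $\phi=1+\tau^2f_\N$, and let $q\in\M\setminus\N$ and $T\ge0$.
\begin{enumerate}
\item $|S(q,\eps,T)|\le(1+\eta)\phi(q)e^{-(4c-\eta)\eps T}$.
\item If $\phi(q)\le2$, then $|S(q,\eps,T)|\ge(1-\eta)e^{-(4c+\eta)\eps T}$.
\item The dimension of $\{s\in[0,1]:\liminf_{t\to\infty}\lambda(g_tu_sq)\ge\eps\}$ is within $\eta\eps$ of $1-2c\eps$.
\end{enumerate}
\end{prop}

\begin{proof}
Again it suffices to obtain $O(\eta)$ in place of $\eta$. Take $\N$ and $\tau_0$ from Proposition~\ref{prop:block}, and $B$ from (F2). Assume $\tau<\tau_0/3$ and $(B+1)\tau<\eta$. Put $b=\lceil e^{2\tau/\eps}\rceil$ and $T_0=\frac12\log b$, so that $\eps T_0\to\tau$.

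The \emph{children} of $q$ are the points $q_j=g_{T_0}u_{j/b}q$, $0\le j<b$. The child $q_j$ corresponds to the interval $I_j=[j/b,(j+1)/b]$. Descendants of generation $k$ correspond in the same way to the $b$-adic intervals of length $b^{-k}$. Call a point \emph{good} if $\phi\le2$ there. The good points lie in a compact subset of $\M\setminus\N$ that does not depend on $\eps$. For small $\eps$, (F2) gives
\begin{equation}\label{eq:drift}
\frac1b\sum_jf_\N(q_j)\le\tau^2f_\N(q)+B.
\end{equation}
So at most a proportion $(B+1)\tau^2<\eta\tau$ of the children of a good point fail to be good.

Suppose $q$ and $q_j$ are good, and let $s,s'\in I_j$. The point $g_{T_0}u_sq$ lies in a fixed compact set. Hence if $\lambda(g_tu_sq)<2\eps$ with $t\le T_0$, then $e^{-2(T_0-t)}=O_\tau(\eps)$. The points $g_tu_sq$ and $g_tu_{s'}q$ then differ by $u_\xi$ with $\xi=O_\tau(\eps)$, and their values of $\lambda$ have ratio $1+O_\tau(\eps)$.

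Call $q_j$ \emph{safe} if it is good and $I_j\subset S(q,\eps,T_0)$. Call it \emph{viable} if $I_j$ meets $S(q,\eps,T_0)$. By the last paragraph, the interval of a good child that is not safe misses $S(q,(1+\eta)\eps,T_0)$. Likewise the interval of a good viable child lies in $S(q,(1-\eta)\eps,T_0)$. Proposition~\ref{prop:block} now shows that a good point has
\begin{align*}
&\text{at least }b\,e^{-(4c+O(\eta))\eps T_0}\text{ safe children},\\
&\text{at most }b\,e^{-(4c-O(\eta))\eps T_0}\text{ viable children}.
\end{align*}

Start from a good point and keep this minimal number of safe children at every step. This proves (2) when $T$ is a multiple of $T_0$. Other values of $T$ cost a factor $e^{O(\tau)}$. The resulting Cantor set consists of points that survive for all time, and its dimension is at least $1-(2c+O(\eta))\eps$. By (\ref{eq:drift}), every $q\notin\N$ has a good descendant. This gives the lower bound in (3).

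For the upper bounds we claim that, for all $q\notin\N$,
\begin{equation}\label{eq:super}
\frac1b\sum_{q_j\text{ viable}}\phi(q_j)\le e^{-(4c-O(\eta))\eps T_0}\phi(q).
\end{equation}
If $q$ is good, then by (\ref{eq:drift}) the left side exceeds the proportion of viable children by at most $\eta\tau$, and $\phi(q)\ge1$. If $q$ is not good, then $\phi(q)>2$, and the left side is at most $1+\tau^2\phi(q)+B\tau^2\le\frac34\phi(q)$. This proves the claim.

By (\ref{eq:super}), the set $S(q,\eps,kT_0)$ is covered by at most $\phi(q)b^ke^{-(4c-O(\eta))\eps kT_0}$ intervals of length $b^{-k}$. This proves (1), and shows that the points surviving for all time have dimension at most $1-(2c-O(\eta))\eps$. The set in (3) is covered by countably many affine images of such sets, one for each descendant of $q$, with $(1-\eta)\eps$ in place of $\eps$. This completes the proof.
\end{proof}

\subsection{Consequences}

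\begin{proof}[Proof of Theorem~\ref{thm:disc}]
The orbit of $q$ meets no exceptional set. By Proposition~\ref{prop:iterate}(3), the directions with $\liminf\lambda(g_tr_\theta q)\ge\eps$ have dimension $1-2c\eps+o(\eps)$, uniformly in $q$. A saddle connection $\gamma$ at angle $\alpha$ from the vertical satisfies $\min_t\frac12|g_t\gamma|^2=|\gamma|^2|\sin\alpha\cos\alpha|$, with the minimum at $e^{2t}=|\cot\alpha|$. So, outside the countable set of directions of saddle connections,
$$\liminf_{t\to\infty}\lambda_\sad(g_tr_\theta q)=\liminf_{|\gamma|\to\infty}|\gamma|^2|\theta-\theta_\gamma|.$$
This gives the first formula. The second follows from Lemma~\ref{lem:hyp} and (\ref{eq:ca}), on letting $a$ and $\eta$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
In Proposition~\ref{prop:iterate} take $\tau$ so small that $\phi(q)\le1+\eta$. Since $\eta$ is arbitrary, $|S(q,x/T,T)|\to e^{-4cx}$. The same holds for every point $g_tu_sq$, and a bounded initial interval of time has no effect in the limit. So the limit holds for $s$ uniform in any interval, and hence for any absolutely continuous distribution of $s$. For $|\theta|<\pi/2$ we have $g_tr_\theta=k_tg_{t+\log\cos\theta}u_{\tan\theta}$ with $k_t\to I$. The limit therefore holds on the circle as well. Now apply Lemma~\ref{lem:hyp} and (\ref{eq:ca}).
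\end{proof}

\begin{cor}\label{cor:ambient}
In every nonempty open subset of $\M$,
\begin{align*}
\codim\{q:\liminf_{t\to\infty}\lambda_\sad(g_tq)\ge\eps\}&=2c_\sad\,\eps+o(\eps),\\
\codim\{q:\liminf_{t\to\infty}\ell(g_tq)\ge\eps\}&=\tfrac1\pi c_\cyl\,\eps+o(\eps).
\end{align*}
\end{cor}
\begin{proof}
Applied to the points $g_tu_sq$, Proposition~\ref{prop:iterate}(3) holds in every interval of $s$. With Lemmas~\ref{lem:fubini} and~\ref{lem:hyp} this bounds the codimensions from above.

For the other bound we may discard $\N$, which has codimension at least $2$. What remains of the first set is covered by countably many images under the flow of sets
$$A=\{q\in K:\lambda_\sad(g_tq)\ge(1-\eta)\eps\text{ for all }t\ge0\},$$
with $K\subset\M\setminus\N$ compact. By Lemma~\ref{lem:near}, for large $T$ the points within $e^{-2T}/T$ of $A$ satisfy $\lambda_\sad\ge(1-2\eta)\eps$ up to time $T$. By Proposition~\ref{prop:iterate}(1) and the $u_s$-invariance of $\mu$, they have measure $O(e^{-(4c_\sad-O(\eta))\eps T})$. Now use (\ref{eq:cover}). For the second set, apply Lemma~\ref{lem:near} to $\ell$, and then use $\lambda_\cyl\ge\ell/2\pi$.
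\end{proof}

\section{Entropy and dimension in the stratum}\label{S:entropy}

\subsection{Entropy and volume}
For a set $E\subset\M$ and a time step $\sigma>0$, let $E(\sigma,n,\eta)$ be the set of $q$ such that $g_{i\sigma}q\in E$ for at least $(1-\eta)n$ of the indices $1\le i\le n$. The next lemma is a version of the estimates of Bowen and Ruelle \cite{BR} and Young \cite{Yo}.

\begin{lemma}\label{lem:volume}
Let $0<\eta<1$.
\begin{enumerate}
\item Let $m$ be an ergodic $g_t$-invariant probability measure on $\M$. Let $F$ be compact with $m(F)\ge1-\eta/2$, and let $E$ be a neighborhood of $F$. Then for each $\sigma>0$,
$$\liminf_{n\to\infty}\frac1{n\sigma}\log\mu(E(\sigma,n,\eta))\ge-\Delta(m).$$
In particular $h(m)\le d$.
\item Let $X$ be a compact invariant subset of $\M$, or of $\Q_g$ if $\M$ is the principal stratum. Then $X$ has a neighborhood $E$ with
$$\mu\{q:g_tq\in E\text{ for }0\le t\le T\}=O(e^{-(\Delta(X)-\eta)T}).$$
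\end{enumerate}
\end{lemma}

\begin{proof}
Both $\M$ and $\Q_g$ are images of manifolds under proper, finite-to-one, equivariant maps; for $\M$ see \cite{EMM}. Such maps preserve entropy, so we work on these manifolds.

The cone over $\M$ is modeled on $V\oplus iV$, where $V$ is a real vector space of dimension $d$. The measure $\mu$ is the cone measure of a volume on $V\oplus iV$ that is preserved by parallel transport. The flow sends the displacement $v+iw$ at $q$ to $e^tv+ie^{-t}w$ at $g_tq$. Consider the box
$$\{v+iw:e^T\|v\|_{g_Tq}\le\xi,\ \|w\|_q\le\xi\}.$$
If $q$ and $g_Tq$ lie in a fixed compact set, its volume is comparable to $\xi^{2d}e^{-dT}$.

(1) The norms at $g_tq$ and $g_{t'}q$ differ by a factor of at most $e^{|t-t'|}$. So a displacement in the box has norm at most $2\xi$ at every time in $[0,T]$. Along a path of length $l$ the norm changes by a factor of at most $e^l$ \cite[\S5]{AG}. By completeness, for small $\xi$ the straight segment with this displacement exists and has length at most $4\xi$. Rescaling to unit area costs a further distance $O(\xi)$. We conclude that the Bowen ball of any fixed radius about $q$, for the time interval $[0,T]$, has measure at least a constant times $e^{-dT}$, provided $q$ and $g_Tq$ lie in a fixed compact set.

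Put $T=n\sigma$. By Markov's inequality $m(F(\sigma,n,\eta))\ge1/2$. If we also require $q$ and $g_Tq$ to lie in a large compact set, a set of measure at least $1/4$ remains. Given $h'<h(m)$, for small $\xi$ and large $n$ this set contains $e^{h'T}$ points whose Bowen balls of radius $\xi$ are disjoint. This is the lower bound in Katok's entropy formula \cite{Ka}. Its proof uses only the ergodic and Shannon--McMillan--Breiman theorems, and does not need the space to be compact. For small $\xi$ these balls lie in $E(\sigma,n,\eta)$, and (1) follows.

(2) Fix a compact neighborhood of $X$, and take $\xi$ much smaller than the injectivity radius there. For some large $L$, the set $X$ is covered by at most $e^{(h_{\rm top}(X)+\eta)L}$ open Bowen balls of radius $\xi$ for $[0,L]$. Let $E$ be their union. The points that stay in $E$ up to time $T$ are then covered by $O(e^{(h_{\rm top}(X)+\eta)T})$ sets, in each of which any two orbits stay $2\xi$-close up to time $T$. It suffices to show that each of these sets has measure $O(e^{-dT})$.

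Lifts of such orbits to the universal cover that start close together stay close. If $X\subset\M$, the set therefore lies in a box as above, which gives the bound. If $X\subset\Q_g$, use the vertical and horizontal foliations as coordinates. In them $\mu$ is the cone measure of the product of two Thurston measures. The horizontal foliations lie in a bounded set. The vertical foliations, multiplied by $e^T$, lie in the image of a bounded set under a mapping class. Thurston measure is invariant and homogeneous of degree $d=6g-6$, so the bound follows again.
\end{proof}

\subsection{Leaving small sets}
Fix a compact neighborhood $\Omega$ of the identity in $G$, consisting of elements of norm at most $2$, such that the sets $\Omega u_j$, $j\in\Z$, are disjoint. Put $\Omega'=\Omega\{u_s:-1\le s\le0\}$. The next proof adapts the estimate for the probability that a walk on an expander stays in a small set \cite{AKS}.

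\begin{prop}\label{prop:small}
Given $0<\eta<1/3$, there are $\sigma,\kappa>0$ such that every open set $E$ with $\mu(\Omega'E)<\kappa$ satisfies
$$\mu(E(\sigma,n,\eta))\le e^{-(1-3\eta)n\sigma}\quad\text{for all }n.$$
\end{prop}

\begin{proof}
Take $\sigma$ large, with $b=e^{2\sigma}$ an integer. Constants $C$ may depend on $\eta$, but not on $\sigma$ or $n$.

\textit{Step 1.} Let $B_\sigma=\{k\in G:\|k\|\le8e^\sigma\}$, and define an operator on $L^2(\M,\mu)$ by
$$A\psi(q)=\int_{B_\sigma}\psi(kq)\,dk.$$
Then $\|A\|\le\vol(B_\sigma)\le Cb$. The set $B_\sigma$ is bi-invariant under rotations. So $A$ vanishes on the orthogonal complement of the rotation invariant functions, and on those functions it acts as a function of the Laplacian. The spherical functions with eigenvalue at least $(1-\eta^2)/4$ are bounded by $Ce^{-(1-\eta)t}$ at $g_t$. On this part of the spectrum, $A$ has norm at most
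$$C\int_0^{\sigma+3}e^{-(1-\eta)t}e^{2t}\,dt\le Cb\,e^{-(1-\eta)\sigma}.$$
By (F4), the projection $\Pi$ onto the rest of the spectrum has finite rank. Write $1_O$ for multiplication by the indicator function of $O$. Then $\|\Pi1_O\|\to0$ as $\mu(O)\to0$. Hence there is $\kappa=\kappa(\sigma)>0$ such that
\begin{equation}\label{eq:norm}
\|A1_O\|\le Cb\,e^{-(1-\eta)\sigma}\quad\text{whenever }\mu(O)<\kappa.
\end{equation}
We take $O=\Omega'E$.

\textit{Step 2.} Fix $q$ and $J\subset\{1,\dots,n\}$. Let $Y_J(q)$ be the set of $s\in[0,1)$ with $g_{i\sigma}u_sq\in E$ for all $i\in J$. If $s$ has base $b$ digits $j_1,j_2,\dots$, put
$$\gamma_i=g_\sigma u_{j_i/b},\qquad\Gamma_i=\gamma_i\cdots\gamma_1=g_{i\sigma}u_{j_1/b+\dots+j_i/b^i}.$$
Then $g_{i\sigma}u_s=u_\xi\Gamma_i$ with $0\le\xi\le1$. So if $s\in Y_J(q)$, then $\Omega\Gamma_iq\subset O$ for all $i\in J$.

To the string $(j_1,\dots,j_n)$ associate the set of $(k_1,\dots,k_n)\in G^n$ such that $k_i\cdots k_1\in\Omega\Gamma_i$ for every $i$. This set has Haar measure $\vol(\Omega)^n$. It lies in $B_\sigma^n$, because $k_i\in\Omega\gamma_i\Omega^{-1}$. Different strings give disjoint sets, because their elements $\Gamma_n$ differ on the left by $u_j$ with $j$ a nonzero integer. Each string accounts for an interval of length $b^{-n}$. Therefore
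$$|Y_J(q)|\le(b\vol(\Omega))^{-n}\,(A\chi_1A\chi_2\cdots A\chi_n1)(q),$$
where $\chi_i=1_O$ for $i\in J$, and $\chi_i=1$ otherwise.

\textit{Step 3.} Integrate over $q$. By (\ref{eq:norm}) and the $u_s$-invariance of $\mu$,
$$\mu\{q:g_{i\sigma}q\in E\text{ for all }i\in J\}=\int|Y_J(q)|\,d\mu(q)\le C^ne^{-(1-\eta)\sigma|J|}.$$
The sum over all $J$ with $|J|\ge(1-\eta)n$ is at most $(2C)^ne^{-(1-2\eta)n\sigma}$. It remains to choose $\sigma$ with $e^{\eta\sigma}\ge2C$.
\end{proof}

\subsection{Slices along horocycles}
For compactly supported measures the next statement follows from the work of Ledrappier and Young \cite{LY}. We need it in general, and give a direct proof.

\begin{prop}\label{prop:slice}
Let $m$ be an ergodic $g_t$-invariant probability measure on $\M$, and let $Y$ be a $g_t$-invariant Borel set with $m(Y)=1$. Then for $m$-almost every $q$,
$$\dim\{s:u_sq\in Y\}\ge1-\Delta(m)/2.$$
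The same holds for the lower triangular unipotent group.
\end{prop}

\begin{proof}
Replacing $Y$ by the union of the flow lines through a compact subset of positive measure, we may assume that $Y$ is a countable union of compact sets. The Hausdorff content of a compact slice is upper semicontinuous in $q$. So the dimension in question is a Borel function of $q$. It is $g_t$-invariant, and hence almost everywhere constant. Suppose the constant is less than $\delta$. We show that $\Delta(m)\ge2(1-\delta)$.

Given $\eta>0$, choose a compact set $F\subset Y$ with $m(F)\ge1-\eta/2$ on which the dimension is less than $\delta$. Then for every $q\in\M$, the compact set $\{s\in[0,1]:u_sq\in F\}$ has dimension less than $\delta$. It therefore lies in the relative interior of a finite union of dyadic intervals $I\subset[0,1]$ with $\sum|I|^\delta\le1/2$. The same intervals serve for all points near $q$, even if $F$ is slightly enlarged. By compactness there are a neighborhood $E$ of $F$ and an integer $L$ with the following property. For every $q$, the set $\{s\in[0,1]:u_sq\in E\}$ has a cover $\mathcal C(q)$ by dyadic intervals of length at least $2^{-L}$ with $\sum|I|^\delta\le1/2$.

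Let $e^{2\sigma}=2$, and fix $q$. We build a weighted tree of dyadic intervals with root $[0,1]$. An interval $[a,a+2^{-i}]$ has children of two kinds. The first kind are the intervals $a+2^{-i}I$ with $I\in\mathcal C(g_{i\sigma}u_aq)$, of weight $|I|^\delta$. The second kind are its two halves, each of weight $1/4$. The weights of the children sum to at most $1$. The weight of a path is the product of the weights along it.

Each $s\in[0,1]$ follows a path of intervals containing it. From an interval of length $2^{-i}$, it passes to a child of the first kind if $g_{i\sigma}u_sq\in E$, and to a half otherwise. Stop each path when the length first becomes at most $2^{-n}$. The stopped paths have total weight at most $1$. Suppose $g_{i\sigma}u_sq\in E$ for all but at most $\eta n$ of the indices $0\le i<n$. Then the path of $s$ has weight at least $2^{-\delta(n+L)}4^{-\eta n}$. So the set of such $s$ has measure at most $2^{-n}2^{\delta(n+L)}4^{\eta n}$. Integrating over $q$ and using the invariance of $\mu$, we get
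$$\mu(E(\sigma,n,\eta))\le2^{\delta L}e^{-2(1-\delta-2\eta)n\sigma}.$$
Lemma~\ref{lem:volume}(1) gives $\Delta(m)\ge2(1-\delta-2\eta)$, and $\eta$ is arbitrary.

The last assertion follows by applying $r_{\pi/2}$, which reverses the flow and exchanges the two unipotent groups.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:measure}}
Let $Z$ be a $G$-invariant Borel set with $\mu(Z)=0$, and suppose $m(Z)>0$. By ergodicity $m(Z)=1$. Given $\eta$, take $\sigma$ and $\kappa$ from Proposition~\ref{prop:small}, and a compact set $F\subset Z$ with $m(F)\ge1-\eta/2$. The set $\Omega'F$ is compact and lies in $Z$. Hence $F$ has an open neighborhood $E$ with $\mu(\Omega'E)<\kappa$. Comparing Proposition~\ref{prop:small} with Lemma~\ref{lem:volume}(1) gives $\Delta(m)\ge1-3\eta$. For small $\eta$ this contradicts $\Delta(m)<1$. The first assertion follows.

We use it in the following form. If $m(Y)>0$, then
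\begin{equation}\label{eq:meet}
Gq\cap Y\ne\emptyset\quad\text{for $\mu$-almost every }q.
\end{equation}
Indeed, let $F\subset Y$ be compact with $m(F)>0$. Then $GF$ is an invariant Borel set that is not $\mu$-null, so it has full measure by ergodicity.

Now apply Proposition~\ref{prop:slice} to the set of points whose rays equidistribute with respect to $m$. By (\ref{eq:meet}), almost every $G$-orbit contains a horocycle that meets this set in dimension at least $1-\Delta(m)/2$. Passing from the horocycle to the circle proves the second assertion.\qed

\subsection{Proof of Theorem~\ref{thm:stratum}}
We begin with the upper bounds for dimension. Let $E$ be as in Lemma~\ref{lem:volume}(2), and let $K'$ be a compact neighborhood of $X$ in the interior of $E$. The set $W(X)$ is covered by countably many images under the flow of sets $\{q\in K:g_tq\in K'\text{ for all }t\ge0\}$, with $K\subset\M$ compact. By Lemma~\ref{lem:near}, for large $T$ the $e^{-2T}/T$-neighborhood of such a set stays in $E$ for $0\le t\le T$. So (\ref{eq:cover}) gives
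\begin{equation}\label{eq:upper}
\codim W(X)\ge\Delta/2.
\end{equation}
This did not use $\Delta<1$. The corresponding neighborhood of $X\cap K$ stays in $E$ for $|t|\le T$, so $\codim(X\cap\M)\ge\Delta$. If $X\subset\Q_g$, the rest of $X$ lies in strata of codimension at least $2$. The upper bound in (3) follows from (\ref{eq:upper}) and Lemma~\ref{lem:fubini}.

For the lower bounds, the variational principle gives ergodic measures $m$ on $X$ with $\Delta(m)<1$ and $\Delta(m)$ arbitrarily close to $\Delta$. If $X\subset\Q_g$, such an $m$ lives on the principal stratum. Indeed, the other strata have $d\le6g-7$, and Lemma~\ref{lem:volume}(1) bounds the entropy of their measures by $d$. Put $\delta=1-\Delta(m)/2$ and
$$Y=\{q\in X\cap\M:\dim\{s:u_sq\in X\}\ge\delta\}.$$
This is a $g_t$-invariant Borel set, and $m(Y)=1$ by Proposition~\ref{prop:slice}. By (\ref{eq:meet}), for almost every $q$ the directions with $r_\theta q\in W(X)$ have dimension at least $\delta$. Letting $\Delta(m)\to\Delta$ along a sequence proves (3). Lemma~\ref{lem:fubini} then gives (2).

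For (1), let $\bar u_{s'}$ be the transpose of $u_{s'}$. By Proposition~\ref{prop:slice}, $m$-almost every $q$ satisfies $\dim\{s':\bar u_{s'}q\in Y\}\ge\delta$. For such $q$, Marstrand's inequality gives
$$\dim\{(t,s,s'):g_tu_s\bar u_{s'}q\in X\}\ge1+2\delta=3-\Delta(m).$$
So $\{k\in G:kq\in X\}$ has codimension at most $\Delta(m)$. This property depends only on the orbit $Gq$, so by (\ref{eq:meet}) it holds for $\mu$-almost every $q$. Lemma~\ref{lem:fubini} gives $\codim X\le\Delta(m)$, which proves (1).\qed

\subsection{Proof of Theorem~\ref{thm:pmf}}
The vertical foliation of a bounded ray has no closed loop of leaves and is uniquely ergodic \cite{M2}. All rays with such a vertical foliation are asymptotic \cite{M1}. So the condition $\liminf\ell(g_tq)\ge\eps$ depends only on the vertical foliation of $q$. On the principal stratum $\M$ it defines the set $W(X_\eps)$.

In a period chart, the vertical foliation is a piecewise linear function of the real parts of the periods. In the principal stratum this function is a local homeomorphism to $\MF$. So the cone over $W(X_\eps)$ is locally the product of the cone over $D_\eps$ with an open set. The foliations that come from other strata have codimension at least $1$ in $\PMF$. Hence $D_\eps$ and $W(X_\eps)$ have the same codimension whenever the latter is less than $1$. If $h_\eps>6g-7$, Theorem~\ref{thm:stratum}(2) gives
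$$\dim D_\eps=6g-7-\tfrac12(6g-6-h_\eps)=3g-4+\tfrac12h_\eps.$$
By Corollary~\ref{cor:ambient}, the codimension is $c_\cyl\,\eps/\pi+o(\eps)$. Together with (\ref{eq:upper}), this shows that $h_\eps>6g-7$ for small $\eps$.

It remains to identify $c_\cyl$. We claim that almost no surface in the principal stratum has two parallel cylinders. Otherwise two cylinders would stay parallel on an open set. The ratio of their holonomies would be holomorphic and real there, and so constant. The intersection numbers with two disjoint, nonhomotopic curves would then be proportional on an open subset of $\MF$. This is impossible, since they are two of the Dehn--Thurston coordinates.

So $\pi c_\cyl$ is the average number of cylinders whose holonomy $v$ and area $A$ satisfy $|v|^2\le A$. By $G$-invariance, the average distribution of the pairs $(v,A)$ is the product of Lebesgue measure in $v$ with a measure in $A$. The number above therefore equals the average total area of the cylinders with $|v|\le1$. That is, $c_\cyl$ is the area Siegel--Veech constant $c_\area$. For a stratum with zeroes of orders $k_j$, Eskin, Kontsevich and Zorich \cite[Theorem 2]{EKZ} proved that
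$$\lambda_1^++\dots+\lambda_g^+=\frac1{24}\sum_j\frac{k_j(k_j+4)}{k_j+2}+\frac{\pi^2}{3}c_\area.$$
With $4g-4$ simple zeroes the first term on the right is $5(g-1)/18$, and the theorem follows.\qed

\subsection{Proof of Corollary~\ref{cor:iet}}
The exchanges with a connection between discontinuities have codimension $1$ and may be ignored. For any other $f$ and any unit area suspension $q$ of $f$, Vorobets' identity (see \cite[\S1]{HMU}) states that
$$\liminf_{k\to\infty}k\,e_k(f)=\liminf_{t\to\infty}\tfrac12\sys(g_tq)^2.$$
The suspension data are period coordinates on an open subset of the cone over $\M$, and their real parts are the lengths of the intervals. As in the previous proof, the set of exchanges in question has the same codimension as the set of its suspensions. Now apply Corollary~\ref{cor:ambient}.\qed

\end{document}
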